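\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\newcommand{\FB}{\partial_{F}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\Rad}{\mathrm{Rad}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\minus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title[$C^*$-simplicity in CAT(0) geometry]{Strongly proximal sets at infinity and $C^*$-simplicity of discrete isometry groups of CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ act properly on a proper CAT(0) space with finite-dimensional Tits boundary, fixing no point at infinity. We show that the amenable radical of $\Gamma$ is virtually abelian and that the quotient by it is $C^*$-simple. No cocompactness or bound on the local geometry is needed, and examples show that neither hypothesis on the boundary can be dropped. The main tool extends the Adams--Ballmann theorem to all groups: a group of isometries of a proper CAT(0) space preserves either a flat or a minimal strongly proximal set at infinity.
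\end{abstract}

\maketitle

\section{Introduction.}
A discrete group is called {\it $C^*$-simple} if its reduced $C^*$-algebra is simple (we count the trivial group as $C^*$-simple). The basic obstruction to this property is the {\it amenable radical} $\Rad(\Gamma)$, the largest amenable normal subgroup of $\Gamma$: it is trivial whenever $\Gamma$ is $C^*$-simple. For a long time it was unknown whether this is the only obstruction (see de la Harpe's survey \cite{dlH}), until Le Boudec \cite{LB17} found counterexamples among groups acting on trees.

His actions are far from proper, while many of the known positive results concern discrete groups in non-positive curvature. This leads to the following form of the problem:

\begin{question}\label{q:main}
Suppose $\Gamma$ acts properly by isometries on a proper CAT(0) space $X$, and $\Rad(\Gamma)$ is trivial. Is $\Gamma$ $C^*$-simple?
\end{question}

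The answer is known to be positive in several situations. For symmetric spaces it goes back to the work of Bekka, Cowling and de la Harpe \cite{BCH} on Zariski-dense subgroups, and it now holds for all linear groups \cite{BKKO}. If $\Gamma$ contains a rank one isometry, it follows from acylindrical hyperbolicity \cite{Sisto,DGO}. If the action is cocompact, then amenable subgroups are finitely generated and virtually abelian \cite{AB}, so there are only countably many of them, and a criterion of Breuillard, Kalantar, Kennedy and Ozawa \cite{BKKO} applies. More recently the stronger property of selflessness was proved for groups acting on exotic buildings \cite{LLV} and on finite-dimensional cube complexes \cite{ABG}.

A general discrete group of isometries falls outside all these classes. It need not be linear, it need not contain a rank one isometry, and it may have uncountably many amenable subgroups. As far as we know, question \ref{q:main} was open even when $X$ is a Hadamard manifold and $\Gamma$ fixes no point at infinity. Our main result is:

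\medskip\noindent{\bf Theorem A: }{\it Suppose $\Gamma$ acts properly by isometries on a proper CAT(0) space $X$ whose Tits boundary is finite-dimensional, and $\Gamma$ fixes no point of $\bd X$. Then $\Rad(\Gamma)$ is finitely generated and virtually abelian, and $\Gamma/\Rad(\Gamma)$ is $C^*$-simple. In particular, $\Gamma$ is $C^*$-simple if and only if $\Rad(\Gamma)$ is trivial.}\medskip

Dimension here means the geometric dimension of Kleiner \cite{Kleiner}. The Tits boundary is finite-dimensional whenever $X$ is (\cite{CL}, proposition 2.1), and also whenever $X$ has a cocompact isometry group (\cite{Kleiner}, theorem C). Thus theorem A applies to fundamental groups of complete manifolds of non-positive curvature, with no lower bound on the curvature and no condition on the volume, provided they fix no point at infinity.

\subsection{Furstenberg boundaries at infinity}
Let $G$ be a group. A compact $G$-space $Z$ is a {\it $G$-boundary} if it is minimal and {\it strongly proximal}, the latter meaning that every orbit closure in $\Prob(Z)$ contains a Dirac mass. There is a universal $G$-boundary, the Furstenberg boundary $\FB G$, and it governs $C^*$-simplicity:

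\begin{thm}[Kalantar--Kennedy \cite{KK}; see also \cite{BKKO}]\label{thm:KK}
A discrete group $G$ is $C^*$-simple if and only if there is a $G$-boundary in which the fixed set of every non-trivial element has empty interior.
\end{thm}

To use this one has to compare $\FB G$ with the visual boundary $\bd X$. In higher rank $\bd X$ is not a $G$-boundary, and its minimal subsets need not be either: think of a Euclidean factor on which $G$ acts with dense rotational part. For amenable $G$, where $\FB G$ is a point, the comparison is provided by a classical result:

\begin{thm}[Adams--Ballmann \cite{AB}]\label{thm:AB}
An amenable group of isometries of a proper CAT(0) space $X$ preserves a flat or fixes a point of $\bd X$.
\end{thm}

Here, as below, a point counts as a flat. We remove the amenability assumption:

\medskip\noindent{\bf Theorem B: }{\it Let $G$ be any group acting by isometries on a proper CAT(0) space $X$. If $G$ preserves no flat, then $\bd X$ contains a $G$-boundary. Equivalently, there is a continuous equivariant map $\FB G\to\bd X$.}\medskip

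The closest earlier result is due to Bader, Duchesne and L\'ecureux \cite{BDL}. They construct {\it measurable} equivariant maps from measured boundaries, such as Poisson boundaries, when $X$ has finite telescopic dimension. Theorem B needs no assumption on dimension, and it is the continuity of the map that lets us apply theorem \ref{thm:KK}.

The proof averages Busemann functions, as in \cite{AB}, and uses the direction of steepest descent of a convex function, as in Kapovich--Leeb--Millson \cite{KLM}. Continuity comes from the fact that limits of group elements can only decrease angles, so that quantities defined by angles become rigid on minimal sets; Guralnik and Swenson \cite{GS} use this technique to study minimal and incompressible sets for cocompact actions. The remaining ingredient is a drift inequality which holds for all Busemann functions at once (proposition \ref{prop:drift}). It is in the spirit of Izeki's theorem \cite{Izeki} relating zero rate of escape to invariant flats, but its proof is elementary.

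\subsection{Properness and sharpness}
An action is {\it minimal} if $X$ has no non-empty proper closed convex invariant subset. To profit from the properness of an action we need enough $G$-boundaries to control all directions in $X$:

\medskip\noindent{\bf Theorem C: }{\it Suppose $G$ acts minimally on a proper CAT(0) space $X$ with no Euclidean factor and with finite-dimensional Tits boundary, and $G$ fixes no point of $\bd X$. Then every $\eta\in\bd X$ makes an angle greater than $\pi/2$ with some point of some $G$-boundary contained in $\bd X$.}\medskip

This is the only place where dimension is used. The assumption is essential, and without the two hypotheses of theorem A the answer to question \ref{q:main} is negative:

\medskip\noindent{\bf Theorem D: }{\it There is a group $\Gamma$, with $\Rad(\Gamma)$ trivial and $\Gamma$ not $C^*$-simple, which acts properly by isometries
\begin{enumerate}
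\item on a proper CAT(0) space, fixing no point at infinity;
\item on a proper CAT($-1$) space, whose Tits boundary is therefore zero-dimensional.
\end{enumerate}}\medskip

The group is one of Le Boudec's. He already showed in \cite{LB16} that it acts properly on a CAT(0) cube complex. We need a locally finite complex with control at infinity, and we build one on the model of Farley's complexes \cite{Farley}.

\subsection{Overview of the paper}
Section \ref{sec:bary} collects what we need about $G$-boundaries and about barycenters of measures at infinity. This material is essentially known, and we include the short proofs for completeness. Section \ref{sec:dyn} proves the drift inequality and theorem B. Section \ref{sec:main} proves theorems C and A, and section \ref{sec:ex} proves theorem D. Section \ref{sec:disc} discusses what remains open.

\section{Boundaries and barycenters.}\label{sec:bary}
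Throughout, $G$ is a group with the discrete topology. Compact $G$-spaces are non-empty and Hausdorff.

\subsection{$G$-boundaries}
We use three standard facts. The first two are due to Furstenberg \cite{Fur} (see also \cite{Glasner}, chapter III), and the third to Furman \cite{Furman}.
\begin{enumerate}
\item[(F1)] The $G$-boundaries are exactly the images of $\FB G$ under continuous equivariant maps.
\item[(F2)] For every compact $G$-space $Z$ there is a continuous equivariant map $\FB G\to\Prob(Z)$.
\item[(F3)] The kernel of the action of $G$ on $\FB G$ is $\Rad(G)$.
\end{enumerate}

\begin{lemma}\label{lem:push}
If $F\subset\FB G$ is finite and $U\subset\FB G$ is open and non-empty, then $hF\subset U$ for some $h\in G$.
\end{lemma}
\begin{proof}
Assume $F\neq\varnothing$, and let $m$ be the uniform measure on $F$. By strong proximality and minimality, the orbit closure of $m$ contains a Dirac mass at a point of $U$. Hence $(hm)(U)>1-1/|F|$ for some $h$, and then $hF\subset U$.
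\end{proof}

\begin{lemma}\label{lem:usc}
An invariant upper semi-continuous real function on a minimal compact $G$-space is constant.
\end{lemma}
\begin{proof}
Each super-level set is closed and invariant, so it is empty or the whole space.
\end{proof}

\subsection{Measures at infinity}
Let $X$ be a proper CAT(0) space with a base point $o$. Our general reference is \cite{BH}. The boundary $\bd X$ carries the compact cone topology, to which all topological terms refer, and the angular metric $\angle$, which makes it a complete CAT(1) space. We write $r_\eta$ for the ray from $o$ to $\eta$, and $b_\xi$ for the Busemann function of $\xi$ with $b_\xi(o)=0$. One has
\begin{equation}\label{eq:slope}
\lim_{t\to\infty}\frac{b_\xi(r_\eta(t))}{t}=-\cos\angle(\xi,\eta)
\end{equation}
(see \cite{KLM}, section 3). For $m\in\Prob(\bd X)$ and $\eta\in\bd X$ put
\[
f_m=\int b_\xi\,dm(\xi)\,,\qquad \pair{m}{\eta}=\int\cos\angle(\xi,\eta)\,dm(\xi)\,.
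\]
The function $f_m$ is convex and $1$-Lipschitz, it vanishes at $o$, and $f_m(x)$ is jointly continuous in $(m,x)$. For an isometry $g$ we have
\begin{equation}\label{eq:cocycle}
f_{g^{-1}m}(x)=f_m(gx)-f_m(go)\,,\qquad \pair{gm}{g\eta}=\pair{m}{\eta}\,.
\end{equation}

\begin{lemma}[Semi-continuity]\label{lem:semi}
The function $\pair{m}{\eta}$ is upper semi-continuous on $\Prob(\bd X)\times\bd X$. Moreover, if $m_n\to m$, and $x_n\in X$ converge to $\eta\in\bd X$, then
\[
\pair{m}{\eta}\geq\limsup_{n\to\infty}\frac{-f_{m_n}(x_n)}{d(o,x_n)}\,.
\]
\end{lemma}
\begin{proof}
By convexity $f_m(r_\eta(t))/t$ is non-decreasing in $t$. By (\ref{eq:slope}) and dominated convergence,
\[
\pair{m}{\eta}=\inf_{t>0}\frac{-f_m(r_\eta(t))}{t}\,,
\]
which is an infimum of continuous functions. For the second claim fix $t>0$, and let $y_n\in[o,x_n]$ be at distance $t$ from $o$. Then $y_n\to r_\eta(t)$, and $f_{m_n}(y_n)/t\leq f_{m_n}(x_n)/d(o,x_n)$. Let $n\to\infty$ and take the infimum over $t$.
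\end{proof}

Taking Dirac masses, we recover the lower semi-continuity of $\angle$.

\begin{defn}[Weight]
The {\it weight} of $m\in\Prob(\bd X)$ is
\[
w(m)=\max_{\eta\in\bd X}\pair{m}{\eta}\,.
\]
\end{defn}

By lemma \ref{lem:semi} and compactness the maximum is attained, and $w$ is upper semi-continuous. It is invariant under isometries.

Let $C$ be the Euclidean cone over $(\bd X,\angle)$, which is a CAT(0) space (\cite{BH}, II.3.14). For $\xi\in\bd X$, the function $t\eta\mapsto -t\cos\angle(\xi,\eta)$ is the Busemann function of the ray of $C$ through $\xi$, so it is convex. Hence the homogeneous extension of $\pair{m}{\cdot}$ to $C$ is concave.

\begin{lemma}[Barycenters]\label{lem:bary}
If $w(m)>0$, then there is a unique point $c(m)\in\bd X$ with $\pair{m}{c(m)}=w(m)$. For every $\xi\in\bd X$ it satisfies
\begin{equation}\label{eq:var}
\pair{m}{\xi}\leq w(m)\cos\angle(c(m),\xi)\,.
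\end{equation}
\end{lemma}
\begin{proof}
Let $c$ be any maximizer, and let $u_s$, $s\in[0,1]$, be the geodesic of $C$ from $c$ to $\xi$. Its distance from the apex satisfies
\[
|u_s|^2=(1-s)^2+2s(1-s)\cos\angle(c,\xi)+s^2\,.
\]
By concavity and the definition of $w$,
\[
(1-s)w(m)+s\pair{m}{\xi}\leq\pair{m}{u_s}\leq w(m)|u_s|\,.
\]
Both ends equal $w(m)$ at $s=0$, and comparing their derivatives there gives (\ref{eq:var}) for $c$. If $\xi$ is another maximizer, this forces $\angle(c,\xi)=0$.
\end{proof}

\begin{cor}\label{cor:cont}
Suppose $G$ acts on $X$ by isometries, and $M\subset\Prob(\bd X)$ is a minimal closed invariant set on which $w$ takes a positive value. Then $c:M\to\bd X$ is defined, equivariant and continuous.
\end{cor}
\begin{proof}
By lemma \ref{lem:usc}, $w$ equals a constant $w_0>0$ on $M$. The graph of $c$ is $\{(m,\eta)\in M\times\bd X:\pair{m}{\eta}\geq w_0\}$. This set is invariant, and it is closed by lemma \ref{lem:semi}. A map into a compact space with closed graph is continuous.
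\end{proof}

\section{Drift and compression.}\label{sec:dyn}
By corollary \ref{cor:cont}, theorem B reduces to showing that weights do not vanish on minimal sets of measures. They may well vanish when there is a Euclidean factor, and the goal of this section is to show that for minimal actions this is the only problem.

We recall two reductions. First, suppose $G$ fixes no point of $\bd X$. Then $X$ contains a non-empty closed convex invariant subset on which the action is minimal \cite{AB}. Indeed, suppose a chain of such subsets had empty intersection. The projections of $o$ to its members would then leave every compact set. Each $g\in G$ moves these projections by at most $d(o,go)$, so they would accumulate at a fixed point in $\bd X$. Hence Zorn's lemma applies.

Second, a proper CAT(0) space splits as $E\times Y$, where $E$ is a Euclidean space, $Y$ has no non-trivial Clifford translation, and every isometry respects the splitting (\cite{BH}, II.6.15). We say that there is {\it no Euclidean factor} if $E$ is a point. A minimal action on $E\times Y$ induces a minimal action on $Y$.

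\subsection{Affine Busemann functions}
The next lemma is a version of the analysis of flat points in \cite{AB}.

\begin{lemma}\label{lem:affine}
Suppose $G$ acts minimally on a proper CAT(0) space $X$ with no Euclidean factor. Then no Busemann function of $X$ is affine.
\end{lemma}
\begin{proof}
The set $\mathcal{F}$ of all $\xi$ with $b_\xi$ affine is closed and invariant. Suppose it is non-empty. For $\xi\in\mathcal{F}$ and $x\in X$, let $\Phi_\xi(x)$ be the point at distance $1$ from $x$ on the ray from $x$ to $\xi$.

For $x\neq y$, the derivative of $b_\xi$ at $x$ along $[x,y]$ is $-\cos\angle_x(y,\xi)$, by the first variation formula. Since $b_\xi$ is affine, it follows that $\angle_x(y,\xi)+\angle_y(x,\xi)=\pi$. So the rays from $x$ and $y$ to $\xi$ are parallel sides of a flat half-strip (\cite{BH}, II.9.3). Thus $\Phi_\xi$ is an isometric embedding, and $\Phi_\xi(X)$ is closed and convex. As $\Phi_\xi$ moves every point by $1$, it takes each ray to an asymptotic ray. Therefore the maps $\Phi_\xi$ commute with one another. Also, by convexity and \cite{BH}, II.9.8,
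\[
d(\Phi_\xi x,\Phi_{\xi'}x)\leq 2\sin\left(\angle(\xi,\xi')/2\right)\leq\angle(\xi,\xi')\,.
\]

For $\xi\in\mathcal{F}$, formula (\ref{eq:slope}) reads $\cos\angle(\xi,\eta)=-b_\xi(r_\eta(1))$. Hence $\angle$ is continuous on the compact set $\mathcal{F}\times\mathcal{F}$, and for each $\epsilon>0$ there is a finite $\epsilon$-net $\xi_1,\ldots,\xi_k$ in $(\mathcal{F},\angle)$.

Now consider $\delta(x)=\sup_{\xi\in\mathcal{F}}d(x,\Phi_\xi(X))$. This function is finite, convex, continuous and invariant, so it is constant by minimality. By commutativity, the point $x=\Phi_{\xi_1}\cdots\Phi_{\xi_k}(o)$ lies in the image of every $\Phi_{\xi_i}$, so $\delta(x)\leq\epsilon$. Thus $\delta=0$, and each $\Phi_\xi$ is onto. This makes $\Phi_\xi$ a non-trivial Clifford translation, a contradiction.
\end{proof}

\subsection{Uniform drift}
For the rest of this subsection, $G$ acts minimally on a proper CAT(0) space $X$ which has no Euclidean factor and is not a point. Then $X$ is unbounded, since otherwise its circumcenter would be fixed, and so $\bd X\neq\varnothing$.

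\begin{lemma}[Domination]\label{lem:dom}
For all $x,y\in X$ and $\epsilon>0$ there is a finitely supported probability measure $\lambda$ on $G$ such that every convex $1$-Lipschitz function $f$ on $X$ satisfies
\[
f(x)\leq\sum_{g}\lambda(g)f(gy)+\epsilon\,.
\]
\end{lemma}
\begin{proof}
Fix $y$, and let $D$ be the set of $x$ for which the claim holds for every $\epsilon>0$. It contains $y$. It is closed because the functions are $1$-Lipschitz. It is convex, as one sees by taking convex combinations of the measures. It is invariant because the class of functions is invariant. By minimality $D=X$.
\end{proof}

\begin{prop}[Uniform drift]\label{prop:drift}
There are $a>0$ and a finitely supported probability measure $\mu$ on $G$ such that every Busemann function $b$, however normalized, satisfies
\[
\sum_g\mu(g)\,b(go)\geq b(o)+a\,.
\]
\end{prop}
\begin{proof}
By lemma \ref{lem:affine}, for every $\xi$ there is a segment $[y,z]$, with midpoint $x$, such that $b_\xi(y)+b_\xi(z)>2b_\xi(x)$. This is an open condition on $\xi$, and the weak inequality always holds. By compactness there are segments $[y_i,z_i]$ with midpoints $x_i$, $1\leq i\leq k$, and a number $a>0$, such that every Busemann function $b$ satisfies
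\[
\frac1k\sum_i b(x_i)+3a\leq\frac1{2k}\sum_i\big(b(y_i)+b(z_i)\big)\,.
\]
Put $\bar x_1=x_1$, and let $\bar x_j$ be the point a fraction $1/j$ of the way from $\bar x_{j-1}$ to $x_j$. Then $\bar x=\bar x_k$ satisfies $f(\bar x)\leq\frac1k\sum_if(x_i)$ for every convex $f$. Since $b\circ g$ is again a Busemann function, we obtain
\begin{equation}\label{eq:gain}
b(g\bar x)+3a\leq\frac1{2k}\sum_i\big(b(gy_i)+b(gz_i)\big)\qquad\text{for all }g\in G\,.
\end{equation}

Apply lemma \ref{lem:dom} with $\epsilon=a$ to the pairs $(o,\bar x)$, $(y_i,o)$ and $(z_i,o)$. This gives measures $\lambda,\lambda_i,\lambda_i'$ such that, for all $b$ and $g$,
\begin{gather*}
b(o)\leq\sum_h\lambda(h)b(h\bar x)+a\,,\\
b(gy_i)\leq\sum_h\lambda_i(h)b(gho)+a\,,\qquad b(gz_i)\leq\sum_h\lambda'_i(h)b(gho)+a\,.
\end{gather*}
Combining these with (\ref{eq:gain}) proves the claim for the convolution $\mu=\lambda*\frac1{2k}\sum_i(\lambda_i+\lambda_i')$.
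\end{proof}

The drift produces points where $f_m$ is large. Seen from those points, $f_m$ decreases at a definite rate towards $o$:

\begin{prop}[Compression]\label{prop:comp}
There is $\kappa>0$ such that every orbit closure in $\Prob(\bd X)$ contains a measure of weight at least $\kappa$.
\end{prop}
\begin{proof}
Let $L$ be the maximum of $d(o,so)$ over $s$ in the support of $\mu$, and let $m\in\Prob(\bd X)$. Applying proposition \ref{prop:drift} to the functions $b_\xi\circ g$ and integrating gives
\[
\sum_s\mu(s)f_m(gso)\geq f_m(go)+a\qquad\text{for all }g\in G\,.
\]
So we can choose $s_1,s_2,\ldots$ in the support of $\mu$ such that $g_n=s_1\cdots s_n$ satisfies $f_m(g_no)\geq na$. Put $m_n=g_n^{-1}m$ and $x_n=g_n^{-1}o$. Then $na\leq d(o,x_n)\leq nL$, and by (\ref{eq:cocycle})
\[
f_{m_n}(x_n)=-f_m(g_no)\leq-na\,.
\]
Pass to a subsequence along which $m_n\to m'$ and $x_n\to\eta\in\bd X$. By lemma \ref{lem:semi}, $w(m')\geq\pair{m'}{\eta}\geq a/L$.
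\end{proof}

For $A\subset\bd X$ define the {\it polar set}
\[
A^\circ=\{\eta\in\bd X:\angle(\xi,\eta)\leq\pi/2\text{ for all }\xi\in A\}\,.
\]
It is closed by semi-continuity, and $\pi$-convex by the concavity noted before lemma \ref{lem:bary}. We can now state the sharper form of theorem B which we shall need.

\begin{thm}\label{thm:polar}
Suppose $G$ acts minimally on a proper CAT(0) space $X$ with no Euclidean factor. If $A\subset\bd X$ is invariant (possibly empty) and $A^\circ\neq\varnothing$, then $A^\circ$ contains a $G$-boundary.
\end{thm}
\begin{proof}
Since $\bd X\neq\varnothing$, the space $X$ is not a point. The set $A^\circ$ is a compact $G$-space, so (F2) provides a continuous equivariant map $\FB G\to\Prob(A^\circ)$. Its image $M$ is minimal. By proposition \ref{prop:comp}, $w$ takes a positive value on $M$. By corollary \ref{cor:cont} and (F1), $c(M)$ is a $G$-boundary.

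If $m\in M$ and $\xi\in A$, then $\pair{m}{\xi}\geq0$, because $m$ is supported on $A^\circ$. Now (\ref{eq:var}) gives $\angle(c(m),\xi)\leq\pi/2$. Hence $c(M)\subset A^\circ$.
\end{proof}

\begin{proof}[Proof of theorem B]
A fixed point in $\bd X$ is a $G$-boundary, so assume there is none. Choose a closed convex invariant subset on which the action is minimal, and split it as $E\times Y$. If $Y$ is a point, this subset is an invariant flat. Otherwise $Y$ is unbounded, and theorem \ref{thm:polar} with $A=\varnothing$ produces a $G$-boundary in $\bd Y$. Finally, $\bd Y$ embeds in $\bd X$ continuously and equivariantly. The two forms of the conclusion are equivalent by (F1).
\end{proof}

\begin{remark}
If $G$ is an amenable topological group acting continuously, then a $G$-boundary in $\bd X$ carries an invariant probability measure, and so is a point. Thus theorem B contains theorem \ref{thm:AB}.
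\end{remark}

\section{Neighbourhood stabilizers.}\label{sec:main}
We now study the elements which fix an open subset of the Furstenberg boundary. Until we reach the proof of theorem A, we assume that $G$ and $X$ satisfy the hypotheses of theorem C and that $X$ is not a point.

\subsection{Boundaries in all directions}
Finite-dimensionality enters through the following result.

\begin{thm}[Balser--Lytchak \cite{BL}, proposition 1.4]\label{thm:BL}
A finite-dimensional complete CAT(1) space of circumradius at most $\pi/2$ has a point fixed by all of its isometries.
\end{thm}

\begin{proof}[Proof of theorem C]
Let $A$ be the union of all $G$-boundaries contained in $\bd X$. We must show that $A^\circ$ is empty. If it is not, then by theorem \ref{thm:polar} it contains a $G$-boundary, and hence a point $\xi\in A$. All of $A^\circ$ lies within $\pi/2$ of $\xi$. Being closed and $\pi$-convex, $(A^\circ,\angle)$ is a finite-dimensional complete CAT(1) space, and its circumradius is at most $\pi/2$. By theorem \ref{thm:BL}, $G$ fixes a point of $A^\circ$, a contradiction.
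\end{proof}

\begin{cor}\label{cor:proper}
There are points $z_1,\ldots,z_r\in\FB G$ and continuous equivariant maps $\varphi_1,\ldots,\varphi_r:\FB G\to\bd X$ such that the function $\max_i b_{\varphi_i(z_i)}$ has bounded sub-level sets.
\end{cor}
\begin{proof}
For fixed $\xi$, the condition $\angle(\xi,\eta)>\pi/2$ is open in $\eta$. By theorem C, compactness and (F1), there are finitely many points $\xi_i=\varphi_i(z_i)$ such that each $\eta\in\bd X$ satisfies $\angle(\xi_i,\eta)>\pi/2$ for some $i$. If a sub-level set of $\max_ib_{\xi_i}$ were unbounded, it would accumulate at some $\eta\in\bd X$. Lemma \ref{lem:semi} would then give $\cos\angle(\xi_i,\eta)\geq0$ for all $i$.
\end{proof}

\subsection{Horospheres are preserved}
An isometry fixing $\xi$ changes $b_\xi$ by an additive constant. For the elements that concern us, this constant is zero:

\begin{lemma}\label{lem:char}
Let $\varphi:\FB G\to\bd X$ be continuous and equivariant, and suppose $g\in G$ fixes an open set $U\subset\FB G$ pointwise. Then $b_{\varphi(z)}\circ g=b_{\varphi(z)}$ for all $z\in U$.
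\end{lemma}
\begin{proof}
For $z\in U$ the number $\chi(z)=b_{\varphi(z)}(gx)-b_{\varphi(z)}(x)$ is independent of $x$ and continuous in $z$. Suppose $\chi$ does not vanish identically. After replacing $g$ by $g^{-1}$ if necessary and shrinking $U$, we may assume that $\chi\leq-\epsilon<0$ on $U$. The number $\tau=\lim_n d(o,g^no)/n$ is then at least $\epsilon$. It depends only on the conjugacy class of $g$.

Let $F\subset\FB G$ be finite and non-empty. By lemma \ref{lem:push} there is $h$ with $hF\subset U$. Put $g'=h^{-1}gh$. For $z\in F$, the functions $b_{\varphi(z)}\circ h^{-1}$ and $b_{\varphi(hz)}$ differ by a constant, so
\[
b_{\varphi(z)}\big((g')^no\big)=n\chi(hz)\leq-n\epsilon\,.
\]
Hence the points $(g')^no$ accumulate at some $\eta\in\bd X$, and lemma \ref{lem:semi} gives $\cos\angle(\varphi(z),\eta)\geq\epsilon/\tau$ for all $z\in F$.

Thus the closed sets $\{\eta:\cos\angle(\varphi(z),\eta)\geq\epsilon/\tau\}$, for $z\in\FB G$, have the finite intersection property, and so they have a common point. The invariant set $\varphi(\FB G)$ therefore has circumradius less than $\pi/2$ in $(\bd X,\angle)$. Its circumcenter is unique (\cite{BH}, II.2.7), so it is fixed by $G$, a contradiction.
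\end{proof}

\begin{defn}
For a finite set $F\subset\FB G$, let $N_F$ be the subgroup of $G$ consisting of the elements which fix some neighbourhood of $F$ pointwise.
\end{defn}

\begin{prop}\label{prop:bounded}
There is a finite set $F_0\subset\FB G$ such that $N_{F_0}$ fixes a point of $X$.
\end{prop}
\begin{proof}
Take $F_0=\{z_1,\ldots,z_r\}$ from corollary \ref{cor:proper}. By lemma \ref{lem:char}, $N_{F_0}$ preserves each function $b_{\varphi_i(z_i)}$. So its orbits are bounded, and it fixes the circumcenter of any one of them.
\end{proof}

\subsection{The Main Theorem}
So far we have not used properness of the action. It turns proposition \ref{prop:bounded} into a chain condition.

\begin{proof}[Proof of theorem A]
Choose a closed convex invariant subset $E\times Y$ of $X$ on which the action is minimal, with $E$ Euclidean and $Y$ without Euclidean factor. A group acting properly on a Euclidean space is finitely generated and virtually abelian, by Bieberbach's theorem. If $Y$ is a point, this applies to $\Gamma$, and we are done.

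Otherwise, $\bd Y$ is an invariant $\pi$-convex subset of $\bd X$ with the induced angular metric. So it is finite-dimensional and contains no fixed point, and proposition \ref{prop:bounded} applies to the action of $\Gamma$ on $Y$. We obtain a finite set $F_0\subset\FB\Gamma$ and a point $y\in Y$ fixed by $N_{F_0}$. This group acts properly on $E\times\{y\}$. Hence $N_{F_0}$ and all its subgroups are finitely generated and virtually abelian.

Write $R=\Rad(\Gamma)$. By (F3), $R$ is contained in every $N_F$, which proves the first assertion. Also by (F3), $\FB\Gamma$ is a $\Gamma/R$-boundary on which $\Gamma/R$ acts faithfully. By theorem \ref{thm:KK}, it remains to show that no $g\in\Gamma\minus R$ fixes a non-empty open subset $U$ of $\FB\Gamma$ pointwise.

Suppose there were such $g$ and $U$. For each finite $F$, lemma \ref{lem:push} gives $h$ with $hF\subset U$, and then $h^{-1}gh\in N_F\minus R$. So all the groups $Q_F=N_F/R$ are non-trivial. They decrease as $F$ grows, and for $F\supset F_0$ they are finitely generated and virtually abelian. Choose $F_1\supset F_0$ so that the Hirsch length of $Q_{F_1}$ is as small as possible. If this length is zero, choose $F_1$ so that in addition the order of $Q_{F_1}$ is as small as possible.

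Let $z\in\FB\Gamma$. The subgroup $Q_{F_1\cup\{z\}}$ has the same Hirsch length as $Q_{F_1}$, so it has finite index. If $Q_{F_1}$ is finite, the two groups are equal. Since $Q_{F_1\cup\{z\}}$ is finitely generated, it fixes a single open neighbourhood $V_z$ of $z$ pointwise.

Finitely many of these neighbourhoods cover $\FB\Gamma$. Let $Q$ be the intersection of the corresponding groups $Q_{F_1\cup\{z\}}$. Either $Q$ has finite index in the infinite group $Q_{F_1}$, or it equals the non-trivial finite group $Q_{F_1}$. In both cases $Q$ is a non-trivial subgroup of $\Gamma/R$ acting trivially on $\FB\Gamma$. This contradiction finishes the proof.
\end{proof}

The following consequence is a CAT(0) counterpart, for discrete groups, of the theorem of Bekka, Cowling and de la Harpe. Minimality and the absence of fixed points at infinity take the place of Zariski density.

\begin{cor}
Let $X$ be a proper CAT(0) space with finite-dimensional Tits boundary and no Euclidean factor. Every discrete subgroup of $\mathrm{Isom}(X)$ which acts minimally on $X$ and fixes no point of $\bd X$ is $C^*$-simple.
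\end{cor}
\begin{proof}
We may assume that $X$ is not a point. By proposition \ref{prop:bounded} and (F3), the amenable radical fixes a point of $X$. Its fixed set is closed, convex and invariant, so it is all of $X$. Hence the radical is trivial, and theorem A applies.
\end{proof}

\section{The examples.}\label{sec:ex}
Let $\Lambda=\langle s_1,s_2,s_3\mid s_1^2,s_2^2,s_3^2\rangle$. Its Cayley graph $T$ is a trivalent tree, with vertex set $V=\Lambda$. Let $\rho_0$ assign to each vertex the cyclic order $(s_1,s_2,s_3)$ on its edges. Define $\Gamma$ to be the group of automorphisms of $T$ which preserve $\rho_0$ at all but finitely many vertices. It contains $\Lambda$, acting by left multiplication, and $\Lambda$ preserves $\rho_0$ everywhere.

In the notation of \cite{LB16,LB17}, $\Gamma=G(F,F')$ with $F=\ZZ/3\ZZ$ and $F'=\mathrm{Sym}(3)$. The following is a case of the main results of \cite{LB17}.

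\begin{thm}[Le Boudec]\label{thm:LB}
The group $\Gamma$ has trivial amenable radical and is not $C^*$-simple.
\end{thm}

\subsection{A locally finite cube complex}
We define a cube complex $K$. A vertex of $K$ is a pair $x=(S,\rho)$, where
\begin{itemize}
\item $S\subset V$ is the vertex set of a non-empty finite subtree;
\item $\rho$ assigns a cyclic order to each vertex of $V\minus S$, and agrees with $\rho_0$ at all but finitely many of them.
\end{itemize}
For each vertex $(S,\rho)$ and each set $J\subset V\minus S$ of neighbours of $S$ there is a cube of dimension $|J|$. Its vertices are the pairs $(S\cup J',\rho)$ for $J'\subset J$, with $\rho$ restricted accordingly. We call $(S,\rho)$ the {\it lowest vertex} of this cube. The group $\Gamma$ acts on $K$ by cubical automorphisms. For $x=(S,\rho)$ we write
\[
W(x)=S\cup\{v\in V\minus S:\rho(v)\neq\rho_0(v)\}\,.
\]
This is a finite set, and $W(gx)=gW(x)$ for $g\in\Lambda$.

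\begin{lemma}\label{lem:K}
$K$ is a proper CAT(0) space, and $\Gamma$ acts on it properly.
\end{lemma}
\begin{proof}
The edges at $(S,\rho)$ correspond to moves of two kinds. One may add a neighbour of $S$. If $|S|\geq2$, one may delete a leaf of $S$ and choose a cyclic order at it. In particular $K$ is locally finite. A set of moves spans a cube if and only if it contains none of the following pairs:
\begin{itemize}
\item two deletions of the same leaf;
\item the deletion of a leaf and the addition of a neighbour of that leaf;
\item the deletions of both vertices of $S$, when $|S|=2$.
\end{itemize}
Indeed, these are exactly the conditions under which performing all the deletions leaves a non-empty subtree adjacent to every deleted and every added vertex. So all links are flag complexes.

For a finite subtree with vertex set $S_0$, let $K(S_0)$ be the full subcomplex spanned by the vertices $x$ with $W(x)\subset S_0$. It can be built from the vertex $(S_0,\rho_0)$ by adding the other vertices $(S,\rho)$ in order of decreasing $|S|$. Each step attaches one cube, namely the one with lowest vertex $(S,\rho)$ and with $J$ the non-empty set of neighbours of $S$ in $S_0$. It is attached along the union of its faces which miss the lowest vertex, and that union is a deformation retract of the cube. Hence $K(S_0)$ is contractible. These subcomplexes exhaust $K$, so $K$ is simply connected.

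A simply connected cube complex with flag links is CAT(0), and it is complete if it is locally finite (see the appendices of \cite{Leary} for unbounded dimension). So $K$ is a complete, locally compact CAT(0) space, and is therefore proper.

It remains to see that vertex stabilizers are finite. The stabilizer of $(S,\rho)$ has a finite-index subgroup fixing $S$ and all its neighbours. An automorphism which fixes a vertex, one edge at that vertex, and a cyclic order there, fixes all three edges. By induction on the distance from $S$, the subgroup is trivial.
\end{proof}

\begin{lemma}\label{lem:nofix}
$\Lambda$ fixes no point of $\bd K$.
\end{lemma}
\begin{proof}
Suppose it does, and let $r$ be a ray to a fixed point. Then the distances $d(s_ir(t),r(t))$ are bounded independently of $t$.

Define $u:K\to\ell^2(V)$ by sending $(S,\rho)$ to the indicator function of $S$ and extending affinely over cubes. This map is $\Lambda$-equivariant. It is isometric on each cube, and hence $1$-Lipschitz. As $\Lambda$ is non-amenable, there is a constant $C_0$ such that $\|v\|\leq C_0\max_i\|s_iv-v\|$ for all $v\in\ell^2(V)$. So $\|u(r(t))\|$ is bounded.

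Let $x_t=(S_t,\rho_t)$ be the lowest vertex of a cube containing $r(t)$. The function $u(r(t))$ equals $1$ on $S_t$, so $|S_t|\leq N$ for some $N$ independent of $t$. The cube then has dimension at most $N+2$. Hence $d(x_t,r(t))$ is bounded, and so are the distances $d(x_t,s_ix_t)$. In a CAT(0) cube complex, two vertices at distance $d$ are separated by at most $d^2$ hyperplanes, so they are joined by a path of at most $d^2$ edges. Thus there is $D$ such that $x_t$ is joined to each $s_ix_t$ by a path of at most $D$ edges.

Let $v\in W(x_t)$ have maximal word length $\ell$. There are two generators $s,s'$ such that $sv$ and $s'v$ have length $\ell+1$, and these two vertices are at distance $2\ell+2$ in $T$. Now $sv$ lies in $W(sx_t)$ but not in $W(x_t)$. A cyclic order can only be changed by passing through the subtree, so $sv$ belongs to the subtree of some vertex on the path from $x_t$ to $sx_t$. Each move adds at most one vertex, adjacent to the current subtree. Hence $sv$ is within distance $D$ of $S_t$, and likewise so is $s'v$. We conclude that $2\ell+2\leq2D+N$.

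The sets $W(x_t)$ therefore lie in a fixed finite set, so $x_t$ takes only finitely many values. This is impossible, since $x_t$ stays within bounded distance of $r(t)$.
\end{proof}

\begin{proof}[Proof of theorem D]
Part (1) follows from theorem \ref{thm:LB} and lemmas \ref{lem:K} and \ref{lem:nofix}.

For part (2), take the warped product $K'=\RR\times_{e^t}K$. Since $K$ is CAT(0), the space $K'$ is CAT($-1$) by Alexander and Bishop \cite{AlB}. On each slab $[-t_0,t_0]\times K$, lengths of paths are comparable to their lengths in the product metric. A ball of $K'$ lies in such a slab, together with the geodesics from its center, so it is bounded for the product metric. It follows that $K'$ is proper, and that $\Gamma$ acts on it properly through the second factor. In a CAT($-1$) space any two distinct ideal points make the angle $\pi$, so the Tits boundary is discrete.
\end{proof}

\section{Discussion}\label{sec:disc}
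Theorems A and D together describe how question \ref{q:main} depends on the boundary. By theorem A, the Tits boundary of $K$ must be infinite-dimensional, and $\Gamma$ must fix a point of $\bd K'$. The latter is visible directly: it is the end $t\to-\infty$. Note that theorem B applies to $K$, so what fails there is the control provided by theorem C.

The space $K'$ has a zero-dimensional Tits boundary, but it is itself infinite-dimensional. We do not know whether the hypothesis on fixed points can be dropped from theorem A when $X$ is finite-dimensional, or even when $X$ is a Hadamard manifold. The natural approach is to pass to the space transverse to the fixed point. The results of sections \ref{sec:dyn} and \ref{sec:main} up to proposition \ref{prop:bounded} make no use of properness of the action, so they remain available there. However, the action on the transverse space need not be proper, and we lose the chain condition on the groups $N_F$.

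Finally, our argument contracts measures and finite sets, and gives no contraction of open subsets of $\bd X$. For this reason it produces no free subgroups. It also leaves open whether the groups $\Gamma/\Rad(\Gamma)$ of theorem A are selfless, as they are in the settings of \cite{LLV} and \cite{ABG}.

\end{document}
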